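\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\pmax}{p_{\max}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\conv}{conv}

\title{Eliminating Migration on Unrelated Machines\\ with Doubly Logarithmic Delay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jobs are released over time and must be processed on unrelated machines. We ask how much later they finish if each job has to stay on one machine. We prove that forbidding migration raises the optimal maximum flow time by at most $O((\log\log n)^{3/2})$ times the largest processing time, where $n$ is the number of jobs. The assignment LP for maximum flow time has integrality gap $O((\log\log n)^{3/2})$, which improves exponentially on the bound $O(\sqrt{\log n})$ of Bansal, Rohwedder and Svensson. For total flow time we obtain the factor $O(\log P\,(\log\log n)^{3/2})$, where $P$ is the ratio of the largest to the smallest processing time. The proofs rest on a new bound for weighted prefix discrepancy in graphs, which handles restricted assignment, and on a reduction from unrelated machines to restricted assignment that loses only a constant factor. The results are existential: they allow the optimal maximum flow time to be estimated in polynomial time, but they do not give a polynomial-time algorithm for the schedule.
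\end{abstract}

\tableofcontents

%=====================================================================
\section{Introduction}
%=====================================================================

There are $m$ machines and $n$ jobs. Job $j$ is released at time $r_j$ and needs time $p_{ij}$ on each machine $i$ of its eligible set $\Gamma(j)$. Machines of this kind are \emph{unrelated}, and \emph{restricted assignment} is the case in which $p_{ij}$ does not depend on $i\in\Gamma(j)$. A \emph{migratory} schedule may divide a job among several machines, as long as it uses them at different times. A \emph{nonmigratory} schedule gives each job to one machine. The \emph{flow time} of a job is its completion time minus its release date.

Karakostas and Kolliopoulos \cite{KK} determined how much throughput can be lost when migration is forbidden and the due dates are fixed. If each eligible machine can finish a job on its own, the worst-case loss is a factor $\Theta(\sqrt n)$ on unrelated machines and $\Theta(\log n)$ under restricted assignment. This paper considers the complementary measure: every job is kept, and the loss is paid in delay. There are three reasons to do so.
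\begin{enumerate}[label=(\arabic*)]
\item Delay needs no additional resources. Other ways to keep all jobs use more machines or faster ones \cite{MZ,IM,DK}.
\item With a common release date and a common due date, a delay of one largest processing time suffices, by the theorem of Lenstra, Shmoys and Tardos \cite{LST}. Whether a constant multiple of it suffices for maximum flow time with release dates is a well-known open question \cite{BK,BRS}. To our knowledge, the best multiple known in terms of $n$ is $O(\sqrt{\log n})$, even under restricted assignment.
\item The question is a basic case of prefix discrepancy. Already for vectors with two nonzero entries, no bound in terms of $n$ better than the general one of Banaszczyk \cite{Ba} was known to us.
\end{enumerate}

\subsection{Results and techniques}

Let $\pmax$ be the largest processing time, and let $P$ be its ratio to the smallest. With logarithms to base $2$, put
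\[
 \Lambda(n,m)=\log^{3/2}\bigl(2+\min\{m,\log n\}\bigr),\qquad
 \Lambda(n)=\log^{3/2}(2+\log n).
\]
Thus $\Lambda(n,m)$ is both $O((\log\log n)^{3/2})$ and $O(\log^{3/2}m)$. Due dates $d_j$ are \emph{agreeable} if $r_j<r_{j'}$ implies $d_j\le d_{j'}$.

\begin{theorem}[Due dates on unrelated machines]\label{thm:due}
Suppose that the due dates are agreeable and that a migratory schedule meets all of them. Then some nonmigratory schedule without preemptions completes every job $j$ by time
\[
 d_j+O(\Lambda(n,m))\,\pmax .
\]
\end{theorem}

\noindent Applied to the jobs completed by an optimal schedule, the theorem shows that, for agreeable due dates, this extension recovers the entire migratory throughput, whatever the weights.

Let $F_{\rm mig}$ and $F_{\rm nonmig}$ be the optimal maximum flow times with and without migration. Let $F_{\rm LP}$ be the value of the standard assignment LP, which is recalled in Section~\ref{sec:lp}.

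\begin{corollary}[Maximum flow time]\label{cor:max}
On unrelated machines,
\[
 F_{\rm nonmig}\le F_{\rm mig}+O(\Lambda(n,m))\,\pmax
 \qquad\text{and}\qquad
 F_{\rm LP}\le F_{\rm nonmig}\le O(\Lambda(n,m))\,F_{\rm LP}.
\]
In particular, $F_{\rm nonmig}$ can be estimated within a factor $O((\log\log n)^{3/2})$ in polynomial time.
\end{corollary}

\begin{theorem}[Total flow time]\label{thm:total}
On unrelated machines, some preemptive nonmigratory schedule has total flow time at most
\[
 O\bigl((1+\log P)\,\Lambda(n)\bigr)
\]
times that of the best migratory schedule. The same bound holds against the cost of any fractional schedule, in the sense of Definition~\ref{def:frac}.
\end{theorem}

\noindent The bounds of \cite{BRS}, also existential, are $O(\sqrt{\log n})$ for maximum flow time and $O(\log P\sqrt{\log n})$ for total flow time.

Two results lie behind these bounds. Let $\disc(n,m)$ be the least number with the following property. For every sequence of at most $n$ vectors $p_t(e_{a_t}-e_{b_t})\in\R^m$, with $a_t\ne b_t$ and $p_t\in[0,1]$, there are signs $\varepsilon_t\in\{-1,1\}$ such that
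\[
 \Bigl\|\sum_{t\le\tau}\varepsilon_tp_t(e_{a_t}-e_{b_t})\Bigr\|_\infty\le\disc(n,m)\qquad\text{for all }\tau .
\]
This is the offline weighted carpool problem.

\begin{theorem}[Prefix discrepancy]\label{thm:disc}
$\disc(n,m)=O(\Lambda(n,m))$.
\end{theorem}

The second result rounds fractional assignments on unrelated machines. Its terms are defined in Section~\ref{sec:model}. Put
\begin{equation}\label{eq:Delta}
 \Delta(n,m)=\sum_{\ell\ge1}2^{-\ell}\disc(2^\ell n,m).
\end{equation}

\begin{theorem}[Rounding on unrelated machines]\label{thm:round}
Let $x$ be a fractional assignment with $p_{ij}\le1$ whenever $x_{ij}>0$, and let the machines have arbitrary positive weights. There is an integral assignment $X$, whose support lies in that of $x$, such that $\vol(X)\le3\vol(x)$ and
\[
 \load_i(X,I)\le\load_i(x,I)+40\,\Delta(n,m)
\]
for every machine $i$ and every interval $I$ of jobs.
\end{theorem}

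\noindent The proof of Theorem~\ref{thm:round} does not use Theorem~\ref{thm:disc}. Hence a constant bound for the carpool problem would give a constant integrality gap for maximum flow time on \emph{unrelated} machines. The reduction of \cite{BRS} needs a bound for vectors whose two entries have different magnitudes.

\paragraph{Techniques.} The recent proofs of the Koml\'os conjecture \cite{GFL,KL} can satisfy any number of linear constraints, provided that the coefficients of each variable have a bounded sum of squares. Prefix sums fail this test, because a sign affects all later prefixes. We therefore write each sign as a feedback term plus a new variable. The feedback moves load from the more loaded machine to the less loaded one, as in the self-balancing walk of \cite{ALS}. The effect of a variable then spreads by repeated averaging.

Averaging does not make the effect vanish. It persists on a set of machines that stays isolated for a long time, and such sets may be nested. We organize them into a forest of \emph{blocks}. A prefix sum is the average over a root block plus a telescoping sum of differences between the averages of a child and its parent. These differences do decay, so each variable enters them with a sum of squares that is polynomial in the block size $k$. This costs a factor $\sqrt{\log k}$, and the telescoping sum costs a factor $\log k$. Blocks with about $\log n$ machines suffice, since an average over that many machines is concentrated enough for a union bound.

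On unrelated machines, averaging no longer conserves load. We restore conservation with prices that depend on the machine and on time. If each job uses only its cheapest machines, then it costs the same on all of them, and the instance becomes one of restricted assignment. Converting costs back into loads creates an error proportional to the variation of the logarithm of the price. A fixed-point argument provides prices, together with a new fractional assignment that has room for this error.

\subsection{Related work}

\paragraph{Eliminating migration.} On identical machines, $2m-1$ machines suffice to eliminate migration \cite{MZ}. Constant speed suffices on unrelated machines \cite{DK}, and speed can be traded for machine copies under restricted assignment \cite{IM}. For makespan without release dates, the ratio between the nonmigratory and migratory optima is at most $4$, and this is tight \cite{CSV}.

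\paragraph{Flow time.} Maximum flow time has constant-factor algorithms on identical and on related machines \cite{BCM,BC}. On unrelated machines, Bansal and Kulkarni \cite{BK} gave polynomial-time algorithms with ratios $O(\log n)$ for maximum and $O(\log n\log P)$ for total flow time. Bansal, Rohwedder and Svensson \cite{BRS} connected both objectives to prefix discrepancy and replaced $\log n$ by $\sqrt{\log n}$. For total flow time, a ratio $\Omega(\log P)$ is unavoidable in polynomial time unless $\mathrm P=\mathrm{NP}$, already under restricted assignment \cite{GK}.

\paragraph{Prefix discrepancy.} The bound $\disc(n,m)=O(\sqrt{\log n})$ follows from \cite{Ba}. In terms of $m$, the bound $O(m)$ is classical \cite{BG}, and a recent preprint gives $O(\sqrt m)$ \cite{OAI}. Equal weights admit a constant bound by a pairing argument, and \cite{BRS} explains why this argument does not extend to general weights. Liu and Reis \cite{LR} obtain a constant when the rounding need not respect eligibility. A constant with eligibility would follow from a conjecture of Morell and Skutella on unsplittable flows \cite{MS}.

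\paragraph{Ideas taken from earlier work.} Lemma~\ref{lem:split} adapts the splitting argument of Karingula and Lovett \cite{KL}, which builds on the method of Guo, Fang and Lu \cite{GFL}. The idea of combining that method with linear feedback comes from the work on the Steinitz problem in \cite{OAI}. Lemma~\ref{lem:gap} is a form of an estimate for distributed averaging \cite{NOOT}, and Lemma~\ref{lem:halving} is the halving argument of \cite{LSV,BRS}. The passage from loads to flow times follows \cite{BK,BRS}. To our knowledge, the block decomposition, its analysis and the reduction through prices are new. We prove all of these lemmas; the proofs use only standard results, among them the theorems of Kakutani and Pr\'ekopa.

\subsection{Organization of the paper}

Sections~\ref{sec:model} and~\ref{sec:lp} give the model and the LP, and Section~\ref{sec:sign} proves the signing theorem. Part~\ref{part:ra} proves Theorem~\ref{thm:disc} and treats restricted assignment. Part~\ref{part:un} proves Theorem~\ref{thm:round} and derives the scheduling results. Section~\ref{sec:end} lists what remains open.

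%=====================================================================
\section{Model}\label{sec:model}
%=====================================================================

We assume $m\ge2$, adding an unused machine if necessary. The jobs are numbered $1,\dots,n$ in nondecreasing order of release date. If agreeable due dates are given, ties are broken so that these are nondecreasing too. An \emph{interval of jobs} is a possibly empty set of consecutive job numbers. All processing times are positive.

\begin{definition}[Assignments]
A \emph{fractional assignment} is a matrix $x\ge0$ with $\sum_ix_{ij}=1$ for every job $j$ and $x_{ij}=0$ for $i\notin\Gamma(j)$. It is \emph{integral} if all its entries are $0$ or $1$. Given machine weights $\omega_i>0$, put
\[
 \load_i(x,I)=\sum_{j\in I}p_{ij}x_{ij},\qquad
 \vol(x)=\sum_{i,j}\omega_ip_{ij}x_{ij}.
\]
\end{definition}

\begin{definition}[Schedules]\label{def:frac}
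A \emph{fractional schedule} consists of step functions $y_{ij}(\tau)\ge0$ of bounded support, for $i\in\Gamma(j)$, such that
\begin{enumerate}[label=\arabic*.,nosep]
\item $y_{ij}(\tau)=0$ for $\tau<r_j$;
\item $\sum_jy_{ij}(\tau)\le1$ for every machine $i$ and time $\tau$;
\item the numbers $x_{ij}=p_{ij}^{-1}\int y_{ij}$ form a fractional assignment.
\end{enumerate}
Its \emph{cost} is
\[
 \Phi(y)=\sum_{i,j}\int y_{ij}(\tau)\Bigl(\frac{\tau-r_j}{p_{ij}}+1\Bigr)\,d\tau .
\]
A \emph{migratory schedule} is a fractional schedule with values in $\{0,1\}$ and $\sum_iy_{ij}(\tau)\le1$ for all $j$ and $\tau$. It is \emph{nonmigratory} if $x$ is integral.
\end{definition}

\noindent Up to a constant factor and the discretization of time, $\Phi$ is the objective of the time-indexed LP in \cite{BK,BRS}. In a migratory schedule, each of the two terms in the cost of a job is at most its flow time. So $\Phi(y)$ is at most twice the total flow time.

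%=====================================================================
\section{The assignment LP}\label{sec:lp}
%=====================================================================

This section reduces agreeable due dates to constraints on intervals of jobs. The \emph{assignment LP} asks for a fractional assignment with
\begin{equation}\label{eq:lp}
 \load_i(x,[h,j])\le d_j-r_h\qquad\text{for all machines }i\text{ and all }h\le j .
\end{equation}

\begin{lemma}[Loads and schedules]\label{lem:fifo}
Let the due dates be agreeable.
\begin{enumerate}[label=(\alph*),nosep]
\item A migratory schedule that meets all due dates gives a solution of \eqref{eq:lp}.
\item If an integral assignment violates each constraint of \eqref{eq:lp} by at most $\beta$, then a nonmigratory schedule without preemptions completes every job $j$ by time $d_j+\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) All work on the jobs $h,\dots,j$ is done between the times $r_h$ and $d_j$.

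(b) Let each machine run its jobs in numerical order, each as early as possible. Suppose that $j$ runs on $i$, and let $h$ be the first job of the busy period containing $j$. Then $j$ finishes at time $r_h+\load_i(X,[h,j])\le d_j+\beta$, where $X$ is the assignment.
\end{proof}

The value $F_{\rm LP}$ is the least $F$ for which \eqref{eq:lp}, with $d_j=r_j+F$, has a solution that uses only pairs with $p_{ij}\le F$. It can be computed in polynomial time: for each processing time $q$, minimize $F\ge q$ over the solutions that use only pairs with $p_{ij}\le q$.

%=====================================================================
\section{Signing with feedback}\label{sec:sign}
%=====================================================================

This section shows how to choose variables $u_t$ that satisfy many linear constraints, when the two values allowed for $u_t$ depend on the earlier variables. Fix arbitrary functions $\theta_t:\R^{t-1}\to[-\frac12,\frac12]$ for $t=1,\dots,n$. Call $(u_1,\dots,u_t)$ \emph{admissible} if
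\[
 u_j+\theta_j(u_1,\dots,u_{j-1})\in\{-1,1\}\qquad\text{for all }j\le t .
\]

\begin{theorem}[Signing]\label{thm:sign}
Let $\mathcal D$ be a finite family of vectors $\psi\in\R^n$ with $\|\psi\|_2\le1$. Let $L_\psi\ge2$ be numbers such that
\begin{equation}\label{eq:columns}
 \sum_{\psi\in\mathcal D}\frac{\psi_j^2}{L_\psi}\le1\qquad(j=1,\dots,n).
\end{equation}
Then some admissible $u\in\R^n$ satisfies $|\langle\psi,u\rangle|\le C_0\sqrt{\log L_\psi}$ for all $\psi\in\mathcal D$, where $C_0=110$.
\end{theorem}

\noindent The proof has two parts. A density that changes little under coordinate shifts has an admissible point in the convex hull of its support, and the constraints leave room for such a density.

\begin{lemma}[Splitting]\label{lem:split}
Let $0\le t\le n$ and $q\ge0$. Let $f$ be a probability density on $\R^n\times\{0,1\}^q$, with respect to Lebesgue times counting measure, that has a mean $\mu\in\R^{n+q}$. Suppose that $\|f(\cdot+6e_j)-f\|_1\le\frac13$ for all $j\le t$. Then some admissible $(u_1,\dots,u_t)$ satisfies
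\[
 \mu+\sum_{j\le t}u_je_j\in\conv\{f>0\}.
\]
\end{lemma}

\begin{proof}
We use induction on $t$, for all $q$ at once. For $t=0$, the mean of a probability measure in finite dimension lies in the convex hull of any set that carries the measure. Let $t\ge1$.

\noindent\emph{Adding a coordinate.} Put $f_\pm(x)=f(x\pm3e_t)$ and
\[
 f'(x,0)=\tfrac12\max\{f_+(x),f_-(x)\},\qquad
 f'(x,1)=\tfrac12\min\{f_+(x),f_-(x)\}.
\]
This is a probability density with mean $(\mu,\beta)$, where $\beta=\frac12-\frac14\|f_+-f_-\|_1\ge\frac5{12}$. For all real $a,b,a',b'$,
\[
 |\max\{a,b\}-\max\{a',b'\}|+|\min\{a,b\}-\min\{a',b'\}|\le|a-a'|+|b-b'| .
\]
Hence $f'$ satisfies the hypothesis for every $j<t$. By induction there are an admissible $(u_1,\dots,u_{t-1})$ and a finite convex combination
\[
 \Bigl(\mu+\sum_{j<t}u_je_j,\ \beta\Bigr)=\sum_l\lambda_l\,(x_l,b_l),\qquad f'(x_l,b_l)>0 .
\]
The terms with $b_l=1$ have total weight $\beta$.

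\noindent\emph{Choosing $u_t$.} If $b_l=0$, one of the points $x_l\pm3e_t$ lies in $\{f>0\}$, and we move $x_l$ to it. These moves shift the combination by $ce_t$, with $|c|\le3(1-\beta)$. If $b_l=1$, both points lie in $\{f>0\}$, so $x_l$ may be moved anywhere between them. Therefore
\[
 \mu+\sum_{j<t}u_je_j+ye_t\in\conv\{f>0\}\qquad\text{for all }y\in J=[c-3\beta,\,c+3\beta].
\]
The interval $J$ has length $6\beta>2$. Its distance from $0$ is at most $3-6\beta\le\frac12$, so it meets $[-\frac12,\frac12]$. With $\theta=\theta_t(u_1,\dots,u_{t-1})$, it therefore meets $[-1-\theta,1-\theta]$, an interval of length $2$. So $J$ contains an endpoint of that interval, which we take as $u_t$.
\end{proof}

\begin{lemma}[A smooth density]\label{lem:density}
Under the hypotheses of Theorem~\ref{thm:sign}, there is a probability density $f$ on $\R^n$ with mean $0$ such that $\|f(\cdot+6e_j)-f\|_1\le\frac13$ for all $j$, and $|\langle\psi,u\rangle|\le C_0\sqrt{\log L_\psi}$ for all $\psi\in\mathcal D$ whenever $f(u)>0$.
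\end{lemma}

\begin{proof}
Discard any zero vectors. Put $\sigma=26$ and $T_\psi=\sigma\sqrt{2\ln(2704L_\psi)}$. Since $L_\psi\ge2$, we have $T_\psi+\frac\pi2\le C_0\sqrt{\log L_\psi}$. Define
\[
 \chi_\psi(y)=\begin{cases}1,&|y|\le T_\psi,\\ \cos^2(|y|-T_\psi),&T_\psi<|y|<T_\psi+\frac\pi2,\\ 0,&\text{otherwise,}\end{cases}
 \qquad
 f(u)\propto e^{-\|u\|_2^2/(2\sigma^2)}\prod_{\psi}\chi_\psi(\langle\psi,u\rangle).
\]
Each $\chi_\psi$ is even, log-concave and continuously differentiable. Thus $f$ has mean $0$ and the required support. Where $\chi_\psi>0$, put $V_\psi=-\ln\chi_\psi$. The product $V_\psi''\chi_\psi$ equals $0$ for $|y|<T_\psi$ and $2$ for $T_\psi<|y|<T_\psi+\frac\pi2$.

\noindent\emph{One constraint.} Let $\gamma$ be the density of a centered normal variable $Y$ of variance $\sigma^2\|\psi\|_2^2$. Under $f$, the density of $\langle\psi,u\rangle$ is proportional to $\gamma\chi_\psi g$, where $g(y)$ is the Gaussian average of the other cutoffs over the hyperplane $\langle\psi,u\rangle=y$. The function $g$ is even. It is log-concave by Pr\'ekopa's theorem, which says that integrating out variables preserves log-concavity \cite{Pr}. So $g$ is nonincreasing in $|y|$. Comparing it with $g(T_\psi)$ in the numerator and the denominator gives
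\[
 \E_f\,V_\psi''(\langle\psi,u\rangle)
 \le\frac{2\int_{|y|>T_\psi}\gamma g}{\int_{|y|\le T_\psi}\gamma g}
 \le\frac{2\Pr[|Y|>T_\psi]}{\Pr[|Y|\le T_\psi]}
 \le4e^{-T_\psi^2/(2\sigma^2)}=\frac1{676L_\psi}.
\]

\noindent\emph{One coordinate.} Write $f=e^{-U}$ on $\{f>0\}$. On each line parallel to $e_j$, this set is an interval, and $\partial_jf$ tends to $0$ at both of its ends. Integration by parts and \eqref{eq:columns} give
\[
 \int(\partial_jU)^2f=\int(\partial_j^2U)f
 =\frac1{\sigma^2}+\sum_\psi\psi_j^2\,\E_f\,V_\psi''(\langle\psi,u\rangle)\le\frac1{338}.
\]
By the Cauchy--Schwarz inequality, $\|f(\cdot+6e_j)-f\|_1\le6\int|\partial_jU|f\le6/\sqrt{338}<\frac13$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
Apply Lemma~\ref{lem:split}, with $t=n$ and $q=0$, to the density of Lemma~\ref{lem:density}. The constraints define a convex set that contains $\{f>0\}$.
\end{proof}

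%=====================================================================
\part{Restricted assignment}\label{part:ra}
%=====================================================================

\section{Outline of the proof}

We call the vectors in Theorem~\ref{thm:disc} \emph{steps} and the coordinates \emph{machines}. Step $t$ is an edge between the machines $a_t$ and $b_t$, and we write $v_t=e_{a_t}-e_{b_t}$.

It suffices to treat weights $p_t\in[\frac12,1]$. Indeed, steps of weight $0$ can be ignored, and for each $s\ge0$ the steps with $2^{-s-1}<p_t\le2^{-s}$ can be rescaled and signed separately. The resulting errors form a geometric series. We make this assumption until the end of Section~\ref{sec:discproof}, and we put
\[
 k=\max\{2,\lceil\log n\rceil\},\qquad \kappa=\min\{m,2k\}.
\]
Section~\ref{sec:blocks} builds a forest of blocks with at most $\kappa$ machines each. Section~\ref{sec:avg} defines the feedback and bounds the influence of one step on the blocks. Section~\ref{sec:discproof} applies Theorem~\ref{thm:sign}.

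\section{The block forest}\label{sec:blocks}

This section uses only the edges of the steps, not their weights.

\begin{definition}[Blocks]
A \emph{block} is a pair $(A,(s,t])$, where $A$ is a nonempty set of machines and $0\le s\le t\le n$, such that
\begin{enumerate}[label=\arabic*.,nosep]
\item each step in $(s,t]$ has both of its machines in $A$, or neither;
\item the steps in $(s,t]$ with both machines in $A$ form a connected graph on $A$.
\end{enumerate}
The steps in item~2 \emph{belong} to the block. Its \emph{size} is $|A|$, its \emph{start} is $s$, and it \emph{covers} the pairs $(a,\tau)$ with $a\in A$ and $\tau\in\{s,\dots,t\}$.
\end{definition}

\begin{lemma}[Root blocks]\label{lem:roots}
The steps can be reordered, preserving the order of the steps at each machine, so that each step belongs to exactly one of the following \emph{root blocks}:
\begin{enumerate}[label=(\alph*),nosep]
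\item at most $n$ \emph{large} blocks, of sizes between $k$ and $2k$;
\item \emph{final} blocks, of sizes less than $k$, which have a common start and whose machine sets partition the machines.
\end{enumerate}
\end{lemma}

\begin{proof}
Scan the steps, and maintain a partition of the machines into groups, each with a set of open steps. Initially the groups are singletons with no open steps. At step $t$, merge the groups of $a_t$ and $b_t$ if they differ, and add $t$ to the open steps of the resulting group. If this group has at least $k$ machines, output its open steps in their original order and dissolve it into singletons with no open steps. The output steps form a large block, since each merged group had fewer than $k$ machines.

After the scan, output all remaining open steps in their original order. With this last range of steps, the remaining groups form the final blocks. All open steps at a machine are held by its group, so they are output in their original order.
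\end{proof}

\noindent The reordering does not change the values taken by the prefix sums at any machine. From now on we use the new order.

\begin{definition}[Children]\label{def:children}
Let $(A,(s,t])$ be a block with $|A|\ge2$. Put $s_0=s$. For $i=1,2,\dots$, let $s_i\le t$ be the least index such that the steps of the block in $(s_{i-1},s_i]$ connect $A$, as long as such an index exists. This gives $s_0<\dots<s_r$ with $r\ge1$. The \emph{periods} of the block are the possibly empty ranges
\[
 (s_0,s_1-1],\ \dots,\ (s_{r-1},s_r-1],\ (s_r,t].
\]
In each period, the steps of the block form a disconnected graph on $A$. Each component of this graph, paired with the period, is a \emph{child} of the block.
\end{definition}

Each child is a block of smaller size than its parent. The \emph{block forest} consists of the root blocks and all their descendants. Three properties follow from the definition.
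\begin{enumerate}[label=(B\arabic*),nosep]
\item Every block in the forest has size at most $\kappa$, so each period gives at most $\kappa$ children.
\item A step belongs to at most one child of each block, and hence to at most $\kappa$ blocks in all.
\item A pair $(a,\tau)$ covered by a block of size at least $2$ is covered by one of its children.
\end{enumerate}

\section{The averaging process}\label{sec:avg}

This section defines linear functions of $u\in\R^n$ that will turn out to be the prefix sums. Put $\alpha=(8C_0)^{-2}$ and $M_t=I-\alpha v_tv_t^{\mathsf T}$. The matrix $M_t$ replaces the values at $a_t$ and $b_t$ by convex combinations of them and preserves their sum. Define
\begin{equation}\label{eq:process}
 R_0=0,\qquad R_t=M_tR_{t-1}+u_tp_tv_t .
\end{equation}
Then $R_t=\sum_ju_jw_{j,t}$, where $w_{j,t}=M_t\cdots M_{j+1}\,p_jv_j$ for $t\ge j$ and $w_{j,t}=0$ for $t<j$. For a set $A$ of machines, $\avg_A$ denotes the average of the coordinates in $A$. If $(A,(s,t])$ is a block, then $\avg_AR_\tau$ is the same for all $\tau\in\{s,\dots,t\}$.

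\begin{lemma}[Rows and columns]\label{lem:energy}
\begin{enumerate}[label=(\alph*),nosep]
\item For every $t$ and every unit vector $z$, $\sum_j\langle z,w_{j,t}\rangle^2\le1/\alpha$.
\item For every $j$, we have $\|w_{j,t}\|_2^2\le2$ for all $t$, and $\sum_t\langle v_t,w_{j,t-1}\rangle^2\le2/\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\|v_t\|_2^2=2$ and $\alpha\le\frac12$,
\begin{equation}\label{eq:contract}
 M_t^2=I-2\alpha(1-\alpha)v_tv_t^{\mathsf T}\preceq I-\alpha v_tv_t^{\mathsf T}.
\end{equation}
(a) Put $\Sigma_t=\sum_jw_{j,t}w_{j,t}^{\mathsf T}$. Then $\Sigma_0=0$ and $\Sigma_t=M_t\Sigma_{t-1}M_t+p_t^2v_tv_t^{\mathsf T}$. By \eqref{eq:contract} and induction, $\Sigma_t\preceq I/\alpha$.

(b) We have $\|w_{j,j}\|_2^2\le2$. By \eqref{eq:contract}, each step $t>j$ lowers the squared norm by at least $\alpha\langle v_t,w_{j,t-1}\rangle^2$.
\end{proof}

Fix a step $j$, and put
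\[
 h_t=\langle v_t,w_{j,t-1}\rangle^2+[t=j],\qquad
 V(A,\tau)=\sum_{a\in A}\bigl(w_{j,\tau}(a)-\avg_Aw_{j,\tau}\bigr)^2 ,
\]
where $[t=j]$ is $1$ if $t=j$ and $0$ otherwise. By Lemma~\ref{lem:energy}(b), $\sum_th_t\le3/\alpha$.

\begin{lemma}[Spread in a connected range]\label{lem:gap}
Let $(A,(s,t])$ be a block with $2\le|A|\le\kappa$, and let $H$ be the sum of $h_\tau$ over its steps $\tau$. Then $V(A,s)\le\kappa^3H$ and $V(A,t)\le\kappa^3H$.
\end{lemma}

\begin{proof}
Suppose first that $j>s$. Then $V(A,s)=0$. If $j$ does not belong to the block, then $w_{j,t}$ vanishes on $A$. If it does, then $H\ge1$ and $V(A,t)\le2\le\kappa^3$.

Now let $j\le s$, so that the values on $A$ change only by averaging within $A$. In particular, $V(A,t)\le V(A,s)$. Sort the values $w_{j,s}(a)$, $a\in A$, and consider the gap $g$ between two consecutive ones. It divides $A$ into a lower and an upper set. By connectivity, some step of the block joins these sets; let $\tau$ be the first. Before $\tau$, values are averaged only within each set, so the largest lower value does not increase and the smallest upper value does not decrease. Hence $g\le|\langle v_\tau,w_{j,\tau-1}\rangle|\le\sqrt H$. All values at time $s$ thus lie in an interval of length $\kappa\sqrt H$, and $V(A,s)\le\kappa^3H$.
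\end{proof}

For a child block $B$ with machine set $A'$, whose parent has machine set $A$, let $s_B$ be the start of $B$ and put
\[
 z_B=\frac{\one_{A'}}{|A'|}-\frac{\one_A}{|A|},\qquad \hat z_B=\frac{z_B}{\|z_B\|_2}.
\]
Thus $\langle z_B,R_\tau\rangle$ is the difference between the average of the child and that of its parent.

\begin{lemma}[Differences between child and parent]\label{lem:contrast}
\begin{enumerate}[label=(\alph*),nosep]
\item $\|z_B\|_2\le\sqrt2\,\ln(|A|/|A'|)$.
\item For every step $j$, $\ \alpha\sum_B\langle\hat z_B,w_{j,s_B}\rangle^2\le6\kappa^5$, where $B$ ranges over all child blocks in the forest.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $x=|A'|$ and $y=|A|$, so that $1\le x<y$ are integers. Then
\[
 \|z_B\|_2=\sqrt{\frac1x-\frac1y}=\frac{y-x}{y}\sqrt{\frac1x+\frac1{y-x}}\le\sqrt2\,\frac{y-x}y\le\sqrt2\,\ln\frac yx .
\]

(b) Fix a parent with machine set $A$, and let $s_0,\dots,s_r$ be as in Definition~\ref{def:children}. Each child starts at some $s_i$. Its vector $\hat z_B$ is a unit vector supported on $A$ and orthogonal to $\one_A$, so $\langle\hat z_B,w_{j,s_i}\rangle^2\le V(A,s_i)$.

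Each pair $(A,(s_{i-1},s_i])$ is a block, and these blocks have disjoint sets of steps. Since $r\ge1$, every $s_i$ is an endpoint of one of them. Lemma~\ref{lem:gap} gives $\sum_{i=0}^rV(A,s_i)\le2\kappa^3H$, where $H$ is the sum of $h_t$ over the steps of the parent. By (B1), the children of this parent contribute at most $2\kappa^4H$ to $\sum_B\langle\hat z_B,w_{j,s_B}\rangle^2$. By (B2), all parents together contribute at most $2\kappa^5\sum_th_t\le6\kappa^5/\alpha$.
\end{proof}

\section{Proof of the discrepancy theorem}\label{sec:discproof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
\emph{The constraints.} For a unit vector $z$ and a time $s$, write the linear function $\sqrt\alpha\,\langle z,R_s\rangle$ of $u$ as $\langle\psi,u\rangle$. Then $\psi_j=\sqrt\alpha\,\langle z,w_{j,s}\rangle$, and $\|\psi\|_2\le1$ by Lemma~\ref{lem:energy}(a). Let $\mathcal D$ consist of the following four families.
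\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lllll}
\hline
one vector for each & $z$ & $s$ & bound on $\sum_\psi\psi_j^2$ & $L_\psi$\\
\hline
step $t$ & $v_t/\sqrt2$ & $t-1$ & $1$ & $4$\\
child block $B$ & $\hat z_B$ & $s_B$ & $6\kappa^5$ & $24\kappa^5$\\
large block on $A$ & $\one_A/\sqrt{|A|}$ & its start & $n$ & $4n$\\
final block on $A$ & $\one_A/\sqrt{|A|}$ & its start & $1$ & $4$\\
\hline
\end{tabular}
\end{center}
The first two bounds are Lemmas~\ref{lem:energy}(b) and~\ref{lem:contrast}(b). The third holds because there are at most $n$ large blocks. The fourth family uses orthonormal vectors $z$ at a common time $s$, so its sum is at most $\alpha\|w_{j,s}\|_2^2\le1$. Hence \eqref{eq:columns} holds.

\noindent\emph{The signs.} Put $f_t=-(\alpha/p_t)\langle v_t,R_{t-1}\rangle$, a function of $u_1,\dots,u_{t-1}$. Let $\theta_t$ be the point of $[-\frac12,\frac12]$ nearest to $f_t$, and let $u$ be given by Theorem~\ref{thm:sign}. The first family gives $|\langle v_t,R_{t-1}\rangle|\le2C_0/\sqrt\alpha$. Since $p_t\ge\frac12$, it follows that $|f_t|\le4C_0\sqrt\alpha=\frac12$. So $\theta_t=f_t$, and $\varepsilon_t=u_t+f_t$ is a sign. By \eqref{eq:process},
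\[
 R_t=R_{t-1}+\varepsilon_tp_tv_t ,
\]
so the vectors $R_t$ are the signed prefix sums.

\noindent\emph{The bound.} The value at a machine $a$ changes only at steps incident with $a$. If $\tau$ is such a step, its root block covers $(a,\tau)$. By (B3), there is a path of blocks $B_0,\dots,B_q$ from this root, all covering $(a,\tau)$, with machine sets $A_0\supsetneq\dots\supsetneq A_q=\{a\}$. Since block averages are constant,
\[
 R_\tau(a)=\avg_{A_0}R_\tau+\sum_{l=1}^q\langle z_{B_l},R_{s_{B_l}}\rangle .
\]
If $B_0$ is large, the third family gives $|\avg_{A_0}R_\tau|\le C_0\sqrt{\log(4n)/(\alpha k)}=O(1)$. If $B_0$ is final, the fourth gives $|\avg_{A_0}R_\tau|\le C_0\sqrt{2/\alpha}$. By the second family and Lemma~\ref{lem:contrast}(a), the sum has absolute value at most
\[
 C_0\sqrt{\frac{\log(24\kappa^5)}\alpha}\ \sum_{l=1}^q\sqrt2\,\ln\frac{|A_{l-1}|}{|A_l|}
 \ \le\ C_0\sqrt{\frac{2\log(24\kappa^5)}\alpha}\ \ln\kappa .
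\]
This is $O(\log^{3/2}\kappa)=O(\Lambda(n,m))$.
\end{proof}

Since $\Lambda(2^\ell n,m)\le(1+\ell)^{3/2}\Lambda(n,m)$, the theorem and \eqref{eq:Delta} give
\begin{equation}\label{eq:DeltaBound}
 \Delta(n,m)=O(\Lambda(n,m)).
\end{equation}

\section{Rounding under restricted assignment}

This section passes from signs to assignments with any number of machines per job.

\begin{lemma}[Halving]\label{lem:halving}
Let $x$ be a fractional assignment of at most $n$ jobs, let $c_j\in[0,1]$, and let $\ell_0$ be a linear function on assignments. There is an integral assignment $X$, whose support lies in that of $x$, such that $\ell_0(X)\le\ell_0(x)$ and
\[
 \Bigl|\sum_{j\le t}c_j(X_{ij}-x_{ij})\Bigr|\le\Delta(n,m)\qquad\text{for all }i\text{ and }t .
\]
\end{lemma}

\begin{proof}
Suppose that all entries of $x$ are multiples of $2^{-\ell}$, with $\ell\ge1$. For each job $j$, the number of machines at which $x_{ij}$ is an odd multiple is even and at most $2^\ell$. Pair these machines arbitrarily. For each pair $\{a,b\}$ create the vector $c_j(e_a-e_b)$, and list the vectors in the order of their jobs. Choose signs with prefix sums bounded by $\disc(2^\ell n,m)$.

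For a pair with sign $\varepsilon$, add $\varepsilon2^{-\ell}$ to $x_{aj}$ and subtract it from $x_{bj}$. The result is a fractional assignment with entries that are multiples of $2^{-\ell+1}$, and its support has not grown. Each prefix sum changes by at most $2^{-\ell}\disc(2^\ell n,m)$. After reversing all signs if necessary, $\ell_0$ does not increase. Repeating this for $\ell-1,\dots,1$ proves the lemma for dyadic $x$.

In general, approximate $x$ by dyadic assignments within its support. One integral assignment serves infinitely many terms of the sequence, and the inequalities pass to the limit.
\end{proof}

%=====================================================================
\part{Unrelated machines}\label{part:un}
%=====================================================================

\section{Prices}

This section replaces a fractional assignment by one in which each job has the same cost on all machines that it uses. Fix $x$ as in Theorem~\ref{thm:round}. Let $E$ be its support, and let $\mathcal X$ be the polytope of fractional assignments with support in $E$.

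\begin{definition}[Prices and their variation]
A \emph{price system} gives a number $\pi_{ij}>0$ to every machine $i$ and every job $j$, eligible or not. For an interval $I$ of jobs, put
\[
 \var_i(\pi,I)=\sum_{j:\ j,\,j+1\in I}\bigl|\ln\pi_{i,j+1}-\ln\pi_{ij}\bigr| .
\]
The \emph{cost} of job $j$ is $c_j=\min\{p_{ij}\pi_{ij}:(i,j)\in E\}$.
\end{definition}

\begin{lemma}[Equilibrium]\label{lem:prices}
For every $D>0$ there are a price system $\pi$ and an assignment $x'\in\mathcal X$ such that
\begin{enumerate}[label=(\alph*),nosep]
\item $x'_{ij}>0$ only if $p_{ij}\pi_{ij}=c_j$;
\item $\load_i(x',I)+D\var_i(\pi,I)\le\load_i(x,I)+3D$ for every machine $i$ and interval $I$;
\item $\vol(x')\le3\vol(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the simplex of probability distributions $\mu$ on the pairs $(i,I)$, with the empty interval included. Put $\eta=D/\vol(x)$ and
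\begin{align*}
 \pi_{ij}(\mu)&=\eta\,\omega_i+\sum_{I\ni j}\mu_{iI},\\
 g_{iI}(x',\mu)&=\load_i(x',I)-\load_i(x,I)+D\var_i(\pi(\mu),I).
\end{align*}
The prices are bounded away from $0$, so these functions are continuous on $\mathcal X\times\mathcal S$.

\noindent\emph{The fixed point.} Map $(x',\mu)$ to the set of pairs $(x'',\mu'')\in\mathcal X\times\mathcal S$ in which $x''$ minimizes $\sum_{i,j}p_{ij}\pi_{ij}(\mu)x''_{ij}$ and $\mu''$ maximizes $\sum_{i,I}\mu''_{iI}\,g_{iI}(x',\mu)$. This correspondence on a nonempty compact convex set has nonempty convex values and a closed graph. By Kakutani's theorem \cite{Ka}, some $(x',\mu)$ belongs to its own image. Put $\pi=\pi(\mu)$.

The minimality of $x'$ gives (a). The maximality of $\mu$ gives
\[
 G:=\max_{i,I}g_{iI}(x',\mu)=\sum_{i,I}\mu_{iI}\,g_{iI}(x',\mu),
\]
and $G\ge0$ because of the empty interval. We bound the two parts of this sum.

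\noindent\emph{Loads.} Since $x\in\mathcal X$ and $x'$ is a minimizer,
\begin{align*}
 \sum_{i,I}\mu_{iI}\bigl(\load_i(x',I)-\load_i(x,I)\bigr)
 &=\sum_{i,j}p_{ij}\pi_{ij}(x'_{ij}-x_{ij})-\eta\bigl(\vol(x')-\vol(x)\bigr)\\
 &\le D-\eta\vol(x').
\end{align*}

\noindent\emph{Variation.} On machine $i$, the intervals that contain both $j$ and $j+1$ have total weight at most $\min\{\pi_{ij},\pi_{i,j+1}\}$. Also $\min\{a,b\}\,|\ln a-\ln b|\le|a-b|$ for $a,b>0$. Therefore
\[
 \sum_{i,I}\mu_{iI}\var_i(\pi,I)\le\sum_i\sum_{j<n}|\pi_{i,j+1}-\pi_{ij}|\le2 ,
\]
where the last inequality holds because each interval contributes its weight only at its two ends.

Together these give $G+\eta\vol(x')\le3D$. Both terms on the left are nonnegative, so (b) and (c) follow.
\end{proof}

\section{Proof of the rounding theorem}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Write $\Delta=\Delta(n,m)>0$, and apply Lemma~\ref{lem:prices} with $D=8\Delta$.

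\noindent\emph{Rounding costs.} For $s\in\mathbb Z$ let $J_s=\{j:2^{s-1}<c_j\le2^s\}$. Apply Lemma~\ref{lem:halving} to the restriction of $x'$ to each nonempty $J_s$, with the weights $2^{-s}c_j$ and the linear function $\vol$. The results form an integral assignment $X$, whose support lies in that of $x'$, with $\vol(X)\le\vol(x')\le3\vol(x)$. Fix a machine $i$. For all $s$ and $t$, the sum
\[
 S_s(t)=\sum_{j\in J_s,\ j\le t}2^{-s}c_j(X_{ij}-x'_{ij})
\]
satisfies $|S_s(t)|\le\Delta$.

\noindent\emph{From costs to loads.} Put $\varphi_s(z)=e^{-|z-(s-1)\ln2|}$ and $h_s(j)=\varphi_s(\ln\pi_{ij})$. If $j\in J_s$ and $x'_{ij}>0$, then $\pi_{ij}=c_j/p_{ij}\ge c_j>2^{s-1}$. In this case $h_s(j)=2^{s-1}/\pi_{ij}$, and so $p_{ij}=2h_s(j)\,2^{-s}c_j$. If $x'_{ij}=0$, then $X_{ij}=0$ too. Hence, for a nonempty interval $I=[a,b]$,
\begin{align*}
 \load_i(X,I)-\load_i(x',I)
 &=2\sum_s\sum_{j=a}^bh_s(j)\bigl(S_s(j)-S_s(j-1)\bigr)\\
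 &\le2\Delta\sum_s\Bigl(h_s(a)+h_s(b)+\sum_{j=a}^{b-1}|h_s(j+1)-h_s(j)|\Bigr),
\end{align*}
by summation by parts. For every $z$, the sum $\sum_s\varphi_s(z)$ consists of two geometric series of ratio $\frac12$ and is at most $4$. Moreover, $|\varphi_s'|=\varphi_s$ almost everywhere, so $\sum_s|\varphi_s(z)-\varphi_s(z')|\le4|z-z'|$. Consequently,
\[
 \load_i(X,I)\le\load_i(x',I)+8\Delta\var_i(\pi,I)+16\Delta\le\load_i(x,I)+40\Delta ,
\]
by Lemma~\ref{lem:prices}(b).
\end{proof}

\section{Proofs of the scheduling theorems}

\begin{proof}[Proof of Theorem~\ref{thm:due}]
Lemma~\ref{lem:fifo}(a) gives a solution of \eqref{eq:lp}. Apply Theorem~\ref{thm:round} to it, with unit machine weights and all processing times divided by $\pmax$. By \eqref{eq:DeltaBound}, the resulting integral assignment violates each constraint by $O(\Lambda(n,m))\pmax$. Lemma~\ref{lem:fifo}(b) gives the schedule.
\end{proof}

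\begin{proof}[Proof of Corollary~\ref{cor:max}]
The due dates $d_j=r_j+F$ are agreeable, so the first inequality follows from Theorem~\ref{thm:due}. A nonmigratory schedule with maximum flow time $F$ uses only pairs with $p_{ij}\le F$. Hence $F_{\rm LP}\le F_{\rm nonmig}$, by Lemma~\ref{lem:fifo}(a). Conversely, a solution for $F=F_{\rm LP}$ uses only pairs with $p_{ij}\le F_{\rm LP}$. Rounding it as in the previous proof, with $F_{\rm LP}$ in place of $\pmax$, gives maximum flow time $O(\Lambda(n,m))F_{\rm LP}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:total}]
Let $y$ be a fractional schedule, with assignment $x$ and cost $\Phi$. Since a migratory schedule has cost at most twice its total flow time, it suffices to compare with $\Phi$.

\noindent\emph{The assignment.} The \emph{class} of an eligible pair $(i,j)$ is $c(i,j)=\lceil\log p_{ij}\rceil$. At most $2+\log P$ classes occur. Replace each machine $i$ by one virtual machine $(i,c)$ of weight $2^c$ for each class $c$. Job $j$ is eligible on $(i,c(i,j))$, with size $p_{ij}/2^{c(i,j)}\le1$.

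Theorem~\ref{thm:round} and \eqref{eq:DeltaBound} give an integral assignment and a number $D=O(\Lambda(n))$ with two properties. First, the total processing time is at most $3\sum_{i,j}p_{ij}x_{ij}\le3\Phi$. Second, for every machine, class $c$ and range of release dates, the assigned work exceeds that of $x$ by at most $D2^c$.

\noindent\emph{The schedule.} Each machine always runs a pending job of the lowest class, taking the job with the smallest number within that class. At most one pending job of each class has been partly processed.

Fix a machine $i$ and a time $\tau$. Let $B_c(\tau)$ be the remaining work of its pending jobs of class at most $c$. For $r_j\le\tau$ put $\rho_{ij}(\tau)=\int_\tau^\infty y_{ij}$, and let $B_c^*(\tau)$ be the sum of these numbers over the released jobs with $c(i,j)\le c$. We claim that
\begin{equation}\label{eq:backlog}
 B_c(\tau)\le B_c^*(\tau)+2D\,2^c .
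\end{equation}
Suppose that $B_c(\tau)>0$, and let $s$ be the beginning of the current period in which $B_c$ is positive. Then $B_c(\tau)$ is the assigned work of class at most $c$ released in $[s,\tau]$, minus $\tau-s$. The corresponding work under $x$ is smaller by at most $\sum_{c'\le c}D2^{c'}\le2D\,2^c$, and $y$ processes at most $\tau-s$ of it before $\tau$. This proves \eqref{eq:backlog}.

\noindent\emph{Counting pending jobs.} A job of class $c$ has processing time more than $2^{c-1}$. By \eqref{eq:backlog}, machine $i$ has at most $1+4D+2^{1-c}B_c^*(\tau)$ pending jobs of that class. Furthermore,
\[
 \sum_c2^{1-c}B_c^*(\tau)\le4\sum_{j:\,r_j\le\tau}\frac{\rho_{ij}(\tau)}{p_{ij}},
 \qquad
 \int_{r_j}^\infty\rho_{ij}(\tau)\,d\tau=\int y_{ij}(\tau)(\tau-r_j)\,d\tau .
\]
The total flow time is the integral of the number of pending jobs. A machine has pending jobs only while it is busy, and the total busy time is at most $3\Phi$. So the total flow time is at most $3(2+\log P)(1+4D)\Phi+4\Phi$.
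\end{proof}

%=====================================================================
\section{Conclusion}\label{sec:end}
%=====================================================================

For maximum flow time on unrelated machines, and more generally for agreeable due dates, migration can be eliminated with a delay of $O((\log\log n)^{3/2})$ largest processing times. The same factor bounds the integrality gap of the assignment LP and replaces $\sqrt{\log n}$ in the bound for total flow time.

We have not obtained a constant. By Theorem~\ref{thm:round}, it would suffice to prove $\disc(n,m)=O(1)$. Our proof loses in two places: a factor $\sqrt{\log\kappa}$ for the sum of squares in Lemma~\ref{lem:contrast}(b), and a factor $\log\kappa$ for the length of the telescoping sum.

Finding the schedules efficiently is also open, since neither Lemma~\ref{lem:split} nor Lemma~\ref{lem:prices} gives a polynomial-time procedure. Finally, Theorem~\ref{thm:round} bounds loads only from above. We do not know whether the bound of Theorem~\ref{thm:disc} holds, in its two-sided form, for all vectors with two nonzero entries.

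\section*{AI statement}

This paper was produced by an AI system and has not been refereed. Several references, including the 2026 preprints \cite{GFL,KL,OAI}, are cited from memory. They are cited for credit and comparison, and no proof depends on them.

\end{document}
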